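\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arccot}{arccot}

\title[Lagrangian translators with entropy less than three]{The classification of Lagrangian translators in $\C^2$ with entropy less than three}
\author{Claude}
\date{Autonomous unpublished manuscript}

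\begin{document}

\begin{abstract}
We prove that a connected Lagrangian translator in $\C^2$ with entropy less than $3$ is a plane, a grim reaper cylinder or a Joyce--Lee--Tsui translator. This completes the list of possible smooth blow-up limits at density two singularities of rational, almost calibrated Lagrangian mean curvature flow of surfaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

Joyce's programme \cite{Joyce} proposes to decompose a graded Lagrangian in a Calabi--Yau manifold into special Lagrangians by running mean curvature flow through its singularities. For this one needs to know what the flow looks like at the scale where a singularity forms. Tangent flows are unions of special Lagrangian cones \cite{Neves} and do not see this scale. The finer models are smooth ancient solutions.

For surfaces, the simplest singularities have Gaussian density two, so the tangent flow is a pair of planes. Two mechanisms are expected to be generic. In a \emph{neck pinch} the planes are transverse and the model is a Lawlor neck \cite{LSS2,Szeke}. This model is minimal, which makes the behaviour of the mean curvature $H$ delicate. Lotay and Oliveira \cite{LO} showed that $H$ blows up at nondegenerate neck pinches, though more slowly than the second fundamental form $A$. In higher dimensions there are singularities at which $H$ stays bounded \cite{StSu}. In the second mechanism, called a \emph{teardrop} in \cite{Szeke}, the planes meet along a line. The model predicted in \cite{Joyce} is a translator found by Joyce, Lee and Tsui \cite{JLT}. Along such a model $H$ and $A$ blow up at the same rate.

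Lotay, Schulze and Sz\'ekelyhidi \cite{LSS1} proved that an exact, almost calibrated ancient solution in $\C^2$ with entropy less than $3$ is special Lagrangian, a union of planes, or a translator. The special Lagrangians in question are lines and conics for another complex structure, so what remains is to determine the translators. Neves and Tian \cite{NT} described their blow-downs and gave conditions forcing them to be planes, and Castro and Lerma \cite{CL} constructed many examples from pairs of plane curves. To our knowledge it has remained open whether a translator asymptotic to two planes must be one of those in \cite{JLT}. We show that it must.

\subsection{Main result}

All surfaces are smooth, properly immersed and without boundary. A \emph{translator} is a surface with $H=v^\perp$ for a constant vector $v\neq0$. The \emph{entropy} of $L\subset\C^2$ is
\[
\lambda(L)=\sup_{X_0\in\C^2,\ t>0}\frac1{4\pi t}\int_Le^{-|X-X_0|^2/4t}\,d\cH^2 .
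\]
A \emph{grim reaper cylinder} is the product of a grim reaper curve and a line, for some unitary splitting $\C^2=\C\oplus\C$. The \emph{Joyce--Lee--Tsui (JLT) translators} are recalled in \S\ref{ss:JLT}. Up to unitary maps, translations and dilations, they form a one-parameter family, indexed by the oscillation of the Lagrangian angle, which lies in $(0,\pi)$.

\begin{theorem}\label{thm:main}
Let $L\subset\C^2$ be a connected Lagrangian translator with $\lambda(L)<3$. Then $L$ is a plane, a grim reaper cylinder or a JLT translator.
\end{theorem}

\begin{remark}
We make no assumption on exactness, embeddedness, topology, curvature or the Lagrangian angle. In fact, we show that every connected Lagrangian translator in $\C^2$ of finite entropy has bounded angle (Proposition \ref{prop:bounded}).
\end{remark}

Together with \cite{LSS1}, the theorem gives an explicit list of ancient solutions. A \emph{parabola} here means a special Lagrangian given by $\{\zeta_2=\zeta_1^2\}$ in affine complex coordinates for a hyperk\"ahler rotated complex structure.

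\begin{corollary}\label{cor:ancient}
A connected, nonflat, exact, almost calibrated ancient Lagrangian mean curvature flow in $\C^2$ with entropy less than $3$ is a Lawlor neck, a parabola or a JLT translator.
\end{corollary}

\begin{corollary}\label{cor:blowup}
Let $(L_t)_{t\in[0,T)}$ be a compact, rational, almost calibrated Lagrangian mean curvature flow in a compact Calabi--Yau surface, with first singular time $T<\infty$. Suppose that every singular point at time $T$ has Gaussian density less than $3$. Then each nonflat component of a smooth blow-up limit at time $T$ is a Lawlor neck, a parabola or a JLT translator. Moreover, either a JLT translator occurs as such a limit, or
\begin{equation}\label{eq:ratio}
\lim_{t\nearrow T}\frac{\max_{L_t}|H|}{\max_{t'\le t}\max_{L_{t'}}|A|}=0 .
\end{equation}
\end{corollary}

\begin{remark}
Corollary \ref{cor:blowup} lists the possible models. It does not assert that a JLT translator appears at every teardrop singularity. Our method is specific to complex dimension two.
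\end{remark}

\subsection{Organization}

Section \ref{sec:prelim} contains the observation on which the proof rests: Lagrangian translators in $\C^2$ with a given velocity are pseudoholomorphic curves for one fixed almost complex structure, so they intersect positively. In Section \ref{sec:level} we study level sets of the Lagrangian angle and show that the angle is bounded. Section \ref{sec:asymp} determines the asymptotics of $L$ when $\lambda(L)<3$. In Section \ref{sec:count} we deduce that $L$ meets suitable JLT translators at most once, counting multiplicity, and so is never tangent to them. Section \ref{sec:proof} shows that this determines the tangent planes of $L$, and then $L$ itself.

The asymptotic picture in Section \ref{sec:asymp} is that of Neves--Tian \cite{NT}; we need it with smooth convergence and without exactness. The use of the coarea formula to separate sheets of different angle comes from \cite{Neves}. Comparison with a family of tangent model surfaces is a classical idea, going back to Rad\'o and Hopf; see \cite{GM}, and \cite{HIMW} for translators in $\R^3$.

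\section{Preliminaries}\label{sec:prelim}

\subsection{Normalized translators}

We write points of $\C^2$ as $X=(z,x+iy)$, with $z\in\C$ and $x,y\in\R$. Let $J$, $\omega$ and $\Omega=dz\wedge(dx+i\,dy)$ be the standard structures, and put $e=\partial_x$.

Let $L$ be a connected Lagrangian translator. After a unitary map and a dilation, its velocity is $v=-e$. Then $H=-e^\perp=J\nabla y$. We also have $H=J\nabla\theta$, where $\theta$ is the locally defined Lagrangian angle. So after a translation in the $y$ direction,
\begin{equation}\label{eq:normal}
\theta=y\quad\text{on }L,
\end{equation}
meaning that $e^{-iy}\Omega$ restricts to the area form of an orientation of $L$. We then call $L$ \emph{normalized}. Conversely, every Lagrangian satisfying \eqref{eq:normal} is a translator with velocity $-e$. Condition \eqref{eq:normal} is preserved by translations in $z$ and $x$, and by the \emph{screw motions}
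\begin{equation}\label{eq:screw}
(z,x+iy)\longmapsto(e^{ic}z,\ x+i(y+c)),\qquad c\in\R .
\end{equation}
Translators are minimal for a real analytic conformal metric, so they are real analytic. In particular, two connected translators which agree on an open set have the same image.

\subsection{An almost complex structure}

Define real coordinates $a,b$ and real $1$-forms $\alpha,\beta$ by
\[
z=e^{iy}(a+ib),\qquad e^{-iy}dz=\alpha+i\beta .
\]
Thus $\alpha=da-b\,dy$, $\beta=db+a\,dy$ and $|b|=\dist(z,\R e^{iy})$. The coframe $(\alpha,dx,\beta,dy)$ is orthonormal. Let $I$ be the orthogonal almost complex structure whose $(1,0)$-forms are spanned by $\alpha+i\,dx$ and $\beta-i\,dy$.

\begin{lemma}\label{lem:holo}
Let $L$ be a normalized translator.
\begin{enumerate}
\item[(a)] $L$ is an $I$-holomorphic curve.
\item[(b)] If $c$ is a regular value of $y|_L$, then $|db|=|H|\,d\cH^1$ along $L\cap\{y=c\}$. In particular, every component of this level set leaves every compact set.
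\item[(c)] Where $H\ne0$, the functions $(b,y)$ are local coordinates on $L$. There the tangent plane is $\{\alpha+i\,dx=(\kappa+i\eta)(\beta-i\,dy)\}$ for real functions $\kappa,\eta$, and
\begin{equation}\label{eq:system}
a_b=\kappa,\qquad a_y=b+a\kappa+\eta,\qquad x_b=\eta,\qquad x_y=a\eta-\kappa .
\end{equation}
\end{enumerate}
Conversely, a graph over $(b,y)$ satisfying \eqref{eq:system} is Lagrangian with $\theta=y$.
\end{lemma}

\begin{proof}
We have $\omega=\alpha\wedge\beta+dx\wedge dy$ and $e^{-iy}\Omega=(\alpha+i\beta)\wedge(dx+i\,dy)$. Hence
\[
(\alpha+i\,dx)\wedge(\beta-i\,dy)=\omega-i\Im(e^{-iy}\Omega),\qquad \Re(e^{-iy}\Omega)=\alpha\wedge dx-\beta\wedge dy .
\]
So the oriented Lagrangian planes of angle $y$ are exactly the $I$-complex lines. This proves (a).

Since $\beta-i\,dy$ has type $(1,0)$, the restrictions of $\beta$ and $dy$ to $L$ are orthogonal and have the same length $|\nabla y|=|H|$. Along a level curve $\beta=db$, which gives the identity in (b). Thus $b$ is strictly monotone along each component of a regular level set. No component is closed, and (b) follows because $L$ is proper.

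Where $H\ne0$ we have $db\wedge dy=\beta\wedge dy\neq0$ on $L$, and the tangent plane has the stated form. Its real and imaginary parts are \eqref{eq:system}. The same computation gives the converse.
\end{proof}

Note that $y,\kappa,\eta$ determine the tangent plane as a linear subspace of $\C^2$, and that $\kappa,\eta$ are unchanged by translations in $z,x$ and by screw motions.

We will use \emph{positivity of intersections} \cite[\S2.6 and Appendix E]{MS}: if two immersed pseudoholomorphic curves in an almost complex $4$-manifold meet at a point and do not coincide near it, then the intersection is isolated and its local intersection number is positive. This number is at least $2$ if the curves are tangent there.

\subsection{The Joyce--Lee--Tsui translators}\label{ss:JLT}

Given $q_0>0$ and $\vartheta(0)\in\R$, solve
\begin{equation}\label{eq:ode}
p'=1+q^2,\qquad q'=-pq,\qquad \vartheta'=q,\qquad p(0)=0,\quad q(0)=q_0,
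\end{equation}
and put $w=e^{i\vartheta}(p+iq)$. Then $w'=e^{i\vartheta}$, and the curvature vector of $w$ is $w^\perp$. So $\sqrt{2t}\,w$ is an expanding solution of curve shortening flow.

We have $|p(s)|\ge|s|$ and $0<q(s)\le q_0e^{-s^2/2}$. Hence $\vartheta$ is an increasing diffeomorphism from $\R$ onto a bounded interval $S=(\theta_-,\theta_+)$, which we call the \emph{range}. The curve $w$ is asymptotic to the rays through $-e^{i\theta_-}$ and $e^{i\theta_+}$. Its argument $\psi=\vartheta+\arccot(p/q)$ satisfies $\psi'=-q/|w|^2<0$, so
\begin{equation}\label{eq:sector}
\theta_+<\psi<\theta_-+\pi .
\end{equation}
Since $(|w|^2)'=2p$, we have $|w|\geq q_0$. Integrating $\vartheta'$ and $\psi'$ now gives
\[
|S|\le\sqrt{2\pi}\,q_0,\qquad 0<\pi-|S|\le|S|/q_0^2 .
\]
By continuity, every interval of length less than $\pi$ is a range. The range determines $w$, by the comparison argument in the proof of Proposition \ref{prop:asymp}.

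From now on we regard $w$, $\psi$, $k=p/q=\cot(\psi-y)$ and $m=q^{-2}$ as functions of $y=\vartheta\in S$. By \eqref{eq:ode},
\begin{equation}\label{eq:km}
k_y=1+k^2+m,\qquad m_y=2km,\qquad (|w|^2)_y=2k .
\end{equation}
In particular, $k:S\to\R$ is an increasing diffeomorphism. The JLT translator with range $S$ is
\begin{equation}\label{eq:JLT}
V=\Big\{\big(\xi w(y),\ \tfrac12(\xi^2-|w(y)|^2)+iy\big):\ \xi\in\R,\ y\in S\Big\}.
\end{equation}
This is the form given in \cite{JLT,CL}. We use the same name for the images of $V$ under unitary maps, translations and dilations.

The surface $V$ is properly embedded, since $|z|^2+x^2=\frac14(\xi^2+|w|^2)^2$ on it. It is the zero set of the map
\begin{equation}\label{eq:Phi}
\Phi=\Big(a-k(y)b,\ \ x-\tfrac12m(y)b^2+\tfrac12|w(y)|^2\Big):\{y\in S\}\longrightarrow\R^2 .
\end{equation}
By \eqref{eq:km}, it satisfies \eqref{eq:system} with $\kappa=k(y)$ and $\eta=m(y)b$, so it is a normalized translator. For fixed $y$, the function $\eta$ takes every real value on $V$. This gives the following.

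\begin{lemma}\label{lem:tangent}
Let $X=(z,x+iy)$ be a point of a normalized translator $L$ at which $H\neq0$. If $y\in S$ and $k(y)=\kappa(X)$, then some translate of $V$ in the $z$ and $x$ directions is tangent to $L$ at $X$.
\end{lemma}

\subsection{Limits of flows}

Finite entropy implies uniform bounds on area ratios. We use Huisken's monotonicity formula \cite{Huisken}, including its weighted form for nonnegative subsolutions of the heat equation. We also use the compactness theorem for Brakke flows \cite{Ilmanen} and White's local regularity theorem \cite{White}. Recall that $\theta$ and the linear functions solve the heat equation along the flow.

The next lemma is the structure theorem of Neves \cite[Theorem A]{Neves}, in its version for blow-downs; see \cite{NT,LSS1}. In dimension two, special Lagrangian cones are unions of planes.

\begin{lemma}\label{lem:Neves}
Let $(L_t)_{t<0}$ be an ancient graded Lagrangian mean curvature flow in $\C^2$ with bounded angle and finite entropy, and let $r_j\to\infty$. After passing to a subsequence, there are Lagrangian planes $P_1,\dots,P_N$ through $0$, not necessarily distinct, with Lagrangian angles $\theta_1,\dots,\theta_N\in\R$, such that
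\[
\int_{r_j^{-1}L_{r_j^2t}}f(\theta)\varphi\,d\cH^2\longrightarrow\sum_{i=1}^Nf(\theta_i)\int_{P_i}\varphi\,d\cH^2
\]
for all $t<0$, $f\in C^2(\R)$ and $\varphi\in C_c(\C^2)$.
\end{lemma}

\begin{lemma}\label{lem:reg}
Suppose graded Lagrangian mean curvature flows in $\C^2$, with uniform bounds on angle and entropy, converge to a Brakke flow. Near any point where the limit has Gaussian density less than $2$, the convergence is smooth with multiplicity one, and the limit is embedded.
\end{lemma}

\begin{proof}
By monotonicity, the Gaussian density ratios of the flows at nearby points and small scales are at most $2-\varepsilon$, for some $\varepsilon>0$. Suppose the curvature were not uniformly bounded near the point. Then the point selection argument of \cite{White} would produce a nonflat smooth ancient graded flow, with bounded angle and entropy at most $2-\varepsilon$. By Lemma \ref{lem:Neves} its blow-down is a single plane, so it is flat by monotonicity, a contradiction. Hence the convergence is smooth, and the density bound allows only one sheet.
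\end{proof}

\section{Level sets of the angle}\label{sec:level}

Let $L$ be a connected normalized translator of finite entropy. The goal of this section is to show that $y$ is bounded on $L$. We do this by measuring the cost of a level curve of $y$ leaving a large box.

For $r\ge1$, consider the eternal flow
\[
L^r_t=r^{-1}(L-r^2te),\qquad t\in\R .
\]
For each $h\in\R$, a point $(z,x+iy)\in L$ corresponds to
\begin{equation}\label{eq:corr}
(z/r,\ h+iy/r)\in L^r_t,\qquad t=x/r^2-h/r .
\end{equation}
Thus $x/r^2$ plays the role of time. Accordingly, we use the boxes
\[
Q=Q_r(\varrho,t_1,t_2)=\{X\in L:\ |z|\le\varrho r,\ \ t_1r^2\le x\le t_2r^2,\ \ |y|\le r\}.
\]
Covering $Q$ by balls of radius $r$ gives $\cH^2(Q)\le Cr^3$, with $C=C(\lambda(L),\varrho,t_1,t_2)$. The integral of $|H|^2$ over a surface is scale invariant, so \eqref{eq:corr} with $|h|\le1$ gives
\begin{equation}\label{eq:box}
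\frac1r\int_Q|H|^2\le \mathcal E:=\int_{t_1-1/r}^{t_2+1/r}\int_{L^r_t\cap B_{\varrho+2}}|H|^2\,d\cH^2\,dt .
\end{equation}
For a regular value $c$ of $y$, define
\[
E(c)=\frac1r\int_{Q\cap\{y=c\}}|db|+\frac1{r^2}\,\cH^1(Q\cap\{y=c\}).
\]
The coarea formula, Lemma \ref{lem:holo}(b) and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cost}
\int_\R E(c)\,dc=\frac1r\int_Q|H|^2+\frac1{r^2}\int_Q|H|\le\mathcal E+C\mathcal E^{1/2}.
\end{equation}

\begin{proposition}\label{prop:bounded}
The oscillation of $y$ on $L$ is bounded by a constant depending only on $\lambda(L)$.
\end{proposition}

\begin{proof}
All constants in this proof depend only on $\lambda(L)$. Suppose that $y$ takes every value of an interval $U$, with $|U|\ge\pi$, on a compact connected set $L'\subset L$. Let $K$ be a large constant, fixed below. Take $r\ge K$ so large that $L'\subset Q_r(1,-\frac12,\frac12)$.

We first show that $L$ can cross a suitable cylinder $\{|z|=\varrho r\}$ only in a few directions. Let
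\[
Z=\{z/r:\ X\in Q_r(2K,-1,1)\}\subset\C .
\]
Let $z'\in Z$ and $|h|\le K$. By \eqref{eq:corr}, the flow $L^r$ passes within distance $1$ of $(z',h)$ at some time in $[-2,2]$. By monotonicity and the area ratio bounds, $L^r_{-3}$ then has area at least $c_1>0$ in the ball of radius $C_1$ about $(z',h)$.

Let $z'$ range over a maximal $2C_1$-separated subset of $Z$, and let $h$ range over $2C_1\Z\cap[-K,K]$. The resulting balls are disjoint and lie in $B_{4K}$, where $L^r_{-3}$ has area at most $CK^2$. So $Z$ is covered by at most $CK$ discs of radius $2C_1$. By averaging, there is $\varrho\in[K,2K]$ such that the circle of radius $\varrho$ meets at most $C$ of these discs.

It follows that the set of $c\in\R/\pi\Z$ for which the line $\R e^{ic}$ passes within distance $2$ of $Z\cap\{|z|=\varrho\}$ has measure at most $C/K$. Fix $K$ so that this is at most $\pi/2$. The remaining values $c\in U$ form a set $U'$ with $|U'|\ge|U|/4$.

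Now let $Q=Q_r(\varrho,-1,1)$ and let $c\in U'$ be a regular value. Follow the level curve $\{y=c\}$ from a point of $L'$ until it first reaches the boundary of $Q$, as it must by Lemma \ref{lem:holo}(b). If it arrives at $|x|=r^2$, its length is at least $r^2/2$. If it arrives at $|z|=\varrho r$, then $|b|$ has increased from at most $r$ to at least $2r$. In both cases $E(c)\ge\frac12$.

Finally, the evolution of area with a cutoff function gives $\mathcal E\le C$. So \eqref{eq:cost} yields $|U|\le C$.
\end{proof}

\section{Asymptotics}\label{sec:asymp}

From now on, $L$ is a connected normalized translator with $\lambda(L)<3$ which is not a plane. Then $y$ is not constant: otherwise $H=0$ and $e$ is tangent to $L$, so $L$ is a minimal cylinder, hence a plane. By Proposition \ref{prop:bounded}, we may put
\[
\theta_1=\inf_Ly<\theta_2=\sup_Ly,\qquad \ell_i=\R e^{i\theta_i}\subset\C,\qquad P_i=\ell_i\times\R e .
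\]
The lines $\ell_1$ and $\ell_2$ may coincide.

Let $r_j\to\infty$, and pass to a subsequence along which $L^{r_j}_t$ converges to a Brakke flow $(\mu_t)_{t\in\R}$. Its spacetime support lies in $\{y=0\}$ and contains all limits of points of the flows $L^{r_j}$.

Apply Lemma \ref{lem:Neves}. There are at most two planes, since $\lambda(L)<3$. Their angles lie in $[\theta_1,\theta_2]$. The monotonicity formula for the subsolutions $(\theta-c)_+^2$ and $(c-\theta)_+^2$ shows that $y$ lies between the least and the greatest of these angles. So there are two planes, with angles $\theta_1$ and $\theta_2$. The only Lagrangian plane through $0$ in $\{y=0\}$ with angle $\theta_i$ is $P_i$. Therefore
\begin{equation}\label{eq:static}
\mu_t=P_1+P_2\qquad\text{for }t<0 .
\end{equation}

We first show that the two planes come from two separate smooth sheets.

\begin{lemma}\label{lem:split}
Suppose that $\mu_t=P_1+P_2$ for all $t<t_0$, where $t_0\ge0$. On each compact subset of $\C^2\times(-\infty,t_0)$ and for large $j$, the flow $L^{r_j}$ consists of two sheets. The $i$th sheet converges smoothly to $P_i$, and $\theta\to\theta_i$ on it. Moreover, $t_0=0$.
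\end{lemma}

\begin{proof}
For each $t'<t_0$, the Gaussian integrals of $\mu_t$ centred at $(0,t')$ are constant. So $H+X^\perp/2(t'-t)\to0$ in $L^2_{\rm loc}$ on $\{t<t'\}$, by the monotonicity formula. Using two values of $t'$, we obtain
\begin{equation}\label{eq:Hzero}
H\to0\quad\text{in }L^2_{\rm loc}\text{ on }\{t<t_0\}.
\end{equation}

Choose a compact interval $U\subset(\theta_1,\theta_2)$ and $\sigma>0$ such that $|\sin(c-\theta_i)|\ge\sigma$ for all $c\in U$ and $i=1,2$. Fix $\varrho>0$, $t_1<0$, $t_2\in(t_1,t_0)$ and $0<\delta<t_0-t_2$. Writing $r=r_j$, put
\[
Q'=Q_r(\varrho,t_1,t_2)\subset Q=Q_r(3\varrho/\sigma,\ t_1-\delta,\ t_2+\delta).
\]
By \eqref{eq:cost} and \eqref{eq:Hzero}, there are regular values $c_j\in U$ with $E(c_j)\to0$.

We claim that $\{y=c_j\}$ misses $Q'$ for large $j$. Otherwise, follow a level curve from $Q'$ until it first reaches the boundary of $Q$. If it arrives at one of the two faces where $x$ is constant, then its length is at least $\delta r^2$. If not, it arrives at a point with $|z|=3\varrho r/\sigma$. There $z$ is within $o(r)$ of $\ell_1\cup\ell_2$, so $|b|\ge2\varrho r$, whereas $|b|\le\varrho r$ on $Q'$. Both cases contradict $E(c_j)\to0$.

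Hence $Q'$ splits into the parts $\{y<c_j\}$ and $\{y>c_j\}$. Each defines a smooth flow, properly immersed in $B_\varrho$ on compact subintervals of $(t_1,t_2)$. By Lemma \ref{lem:Neves}, these two flows converge to $P_1$ and $P_2$ at negative times. By \eqref{eq:Hzero}, their limit measures do not depend on time. White's theorem now gives smooth convergence of each part, and so $\theta\to\theta_i$ on the $i$th part.

Finally, fix a point of $L$ with $\theta_1<y<\theta_2$. By \eqref{eq:corr}, it gives points of $L^{r_j}$ converging to the spacetime origin, at which $\theta$ has this fixed value. So $t_0>0$ is impossible.
\end{proof}

\begin{definition}
An \emph{asymptotic point} of $L$ is a limit $(z,t,y)\in\C\times\R\times\R$ of $(z_j/r_j,\ x_j/r_j^2,\ y_j)$, where $(z_j,x_j+iy_j)\in L$ and $r_j\to\infty$.
\end{definition}

\begin{proposition}\label{prop:asymp}
Let $(z,t,y)$ be an asymptotic point of $L$.
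\begin{enumerate}
\item[(i)] If $t<0$, then $y=\theta_i$ and $z\in\ell_i$ for some $i$.
\item[(ii)] If $\ell_1=\ell_2$, then $z\in\ell_1$.
\item[(iii)] Suppose $\ell_1\neq\ell_2$. Then $\theta_2-\theta_1<\pi$. The conclusion of (i) also holds if $t=0$ and $z\neq0$. If $t>0$, then $y\in(\theta_1,\theta_2)$ and $z=\pm\sqrt{2t}\,w_0(y)$, where $w_0$ is the expander with range $(\theta_1,\theta_2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:corr}, the point $((z,0),t)$ is a limit of points of $L^{r_j}$ at which $\theta\to y$. So (i) follows from Lemma \ref{lem:split}. For (ii), apply the monotonicity formula to the subsolution $\dist(z,\ell_1)^2$, whose Gaussian integrals at time $-1$ tend to zero by \eqref{eq:static}.

Now suppose $\ell_1\ne\ell_2$. By \eqref{eq:static} and monotonicity, the Gaussian density $\Theta$ of $\mu$ at a point $((z,h),t)$ of its support with $t\geq0$ satisfies
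\begin{equation}\label{eq:density}
1\le\Theta\le\sum_{i=1}^2\exp\Big(-\frac{\dist(z,\ell_i)^2}{4t'}\Big)\qquad\text{for all }t'>t .
\end{equation}
Thus $\Theta<2$ if $z\neq0$. If $z=0$, $t>0$ and $\Theta=2$, then equality holds in the monotonicity formula. The flow is then self-similar about this point, so it equals $P_1+P_2$ at all times before $t$. This contradicts Lemma \ref{lem:split}.

By Lemmas \ref{lem:reg} and \ref{lem:split}, the convergence is therefore smooth, with multiplicity one, away from $\{z=0,\ t\le0\}$. The assertion for $t=0$ follows by continuity from $t<0$.

Since $L^r_t+he=L^r_{t-h/r}$, the smooth limit is invariant under translation along $e$. So for $t>0$ it is $\Gamma_t\times\R e$, where $\Gamma_t\subset\C$ is a smooth embedded curve shortening flow. The limit of $\theta$ is a continuous real lift of the tangent direction of $\Gamma_t$. In particular, $\Gamma_t$ has no closed components.

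By \eqref{eq:density}, $\Gamma_t$ lies within distance $C\sqrt t$ of $\ell_1\cup\ell_2$. It is also asymptotic to $\ell_1\cup\ell_2$ at infinity, uniformly on bounded time intervals. Far from the origin, compared with $\sqrt t$, the Gaussian density ratios are close to those of a single plane. So by White's theorem, $\Gamma_t\setminus B_{C\sqrt t}$ consists of four graphs of small slope over the four half-lines. By continuity in time, $\theta$ tends to $\theta_i$ along the two ends asymptotic to $\ell_i$.

Hence $\Gamma_t$ consists of two disjoint arcs. An arc joining the two halves of one line would separate the two halves of the other. So each arc joins a half of $\ell_1$ to an adjacent half of $\ell_2$, and it converges to the wedge they form as $t\searrow0$.

By \S\ref{ss:JLT}, there is an expanding solution coming out of this wedge. Translate it by $\varepsilon$ in both directions along the bisector. For small $t$, our arc lies strictly between the two translates. Near infinity it stays a positive distance from them, on bounded time intervals. By the avoidance principle it lies between them for all $t>0$. Letting $\varepsilon\to0$, we see that the arc is the expanding solution.

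The total turning of this arc has absolute value less than $\pi$, and it equals $\pm(\theta_2-\theta_1)$. Hence $\theta_2-\theta_1<\pi$. The two arcs are then $\pm\sqrt{2t}\,w_0$, with $\theta=y$ at the points $\pm\sqrt{2t}\,w_0(y)$. This proves (iii).
\end{proof}

\section{Intersection estimate}\label{sec:count}

We now count the intersections of $L$ with certain JLT translators. We choose their ranges so that no intersection can escape to infinity. If $\ell_1\ne\ell_2$, let $V_0$ be the JLT translator \eqref{eq:JLT} with range $(\theta_1,\theta_2)$, and let $k_0$ be its function $k$.

\begin{definition}\label{dfn:adm}
Let $V$ be a translate, in the $z$ and $x$ directions, of the JLT translator with range $S=(\theta_-,\theta_+)$. We call $V$ \emph{admissible} in the following cases:
\begin{itemize}
\item $\ell_1\neq\ell_2$ and $S=(\theta_1+c,\theta_2+c)$ with $0<|c|<\theta_2-\theta_1$;
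\item $\ell_1=\ell_2$ and $S$ contains a point of $\theta_1+\pi\Z$.
\end{itemize}
\end{definition}

In both cases $S$ contains at most one of $\theta_1,\theta_2$, and neither is an endpoint of $S$. In the first case $V$ is obtained from $V_0$ by the screw motion \eqref{eq:screw} and a translation, so
\begin{equation}\label{eq:kdiff}
k(y)=k_0(y-c)\neq k_0(y)\qquad\text{for }y\in S\cap(\theta_1,\theta_2).
\end{equation}

\begin{proposition}\label{prop:count}
Let $V$ be admissible. Then $L$ and $V$ meet in finitely many points, and the sum of the local intersection numbers is the number of $i\in\{1,2\}$ with $\theta_i\in S$. In particular, $L$ is nowhere tangent to $V$.
\end{proposition}

Translating both surfaces, we may assume that $V$ is given by \eqref{eq:JLT}. We will slide $V$ in its direction of motion, so put $V_\tau=V+\tau e$ for $\tau\le0$. The following lemma locates the intersections at large scales.

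\begin{lemma}\label{lem:escape}
Let $\tau_j\le0$ and $(z_j,x_j+iy_j)\in L\cap V_{\tau_j}$. Suppose that $r_j^2:=|z_j|^2+|x_j|+|\tau_j|\to\infty$ and
\[
(z_j/r_j,\ x_j/r_j^2,\ y_j,\ \tau_j/r_j^2)\longrightarrow(z,t,y,\tau).
\]
Then $z=0$, $t=\tau<0$, and $y=\theta_i\in S$ for some $i$.
\end{lemma}

\begin{proof}
We have $|z|^2+|t|+|\tau|=1$, and $(z,t,y)$ is an asymptotic point of $L$. Put $t'=t-\tau\ge t$. By \eqref{eq:JLT},
\[
z_j=\xi_jw(y_j),\qquad x_j-\tau_j=\tfrac12\big(\xi_j^2-|w(y_j)|^2\big).
\]

Suppose first that $y$ is an endpoint of $S$, so that $y\notin\{\theta_1,\theta_2\}$. Then $|w(y_j)|\to\infty$, so $\xi_j=o(r_j)$ and $t\le t'\le0$. Also $z\in\R e^{iy}$. Proposition \ref{prop:asymp}(i) excludes $t<0$. So $t=\tau=0$ and $z\neq0$. If $\ell_1\ne\ell_2$, this contradicts Proposition \ref{prop:asymp}(iii). If $\ell_1=\ell_2$, it contradicts Proposition \ref{prop:asymp}(ii), because $\R e^{iy}\neq\ell_1$.

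Hence $y\in S$. Then $t'\ge0$ and $z=\pm\sqrt{2t'}\,w(y)$. Suppose that $t'>0$, so that $z\ne0$. By \eqref{eq:sector}, $z$ lies on no line $\R e^{ic}$ with $c\in S$. We now use Proposition \ref{prop:asymp} in each of three cases.
\begin{itemize}
\item If $\ell_1=\ell_2$, then $z\in\ell_1$, and $\ell_1$ is such a line.
\item If $\ell_1\neq\ell_2$ and $t\le0$, then $y=\theta_i\in S$ and $z\in\ell_i$, which is again such a line.
\item If $\ell_1\neq\ell_2$ and $t>0$, then $w(y)$ and $w_0(y)$ are parallel. This means that $k(y)=k_0(y)$, contrary to \eqref{eq:kdiff}.
\end{itemize}
So $t'=0$. Thus $z=0$ and $t=\tau$, and $\tau<0$ by the normalization. Finally, $y\in\{\theta_1,\theta_2\}$ by Proposition \ref{prop:asymp}(i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Restrict the map $\Phi$ of \eqref{eq:Phi} to $L\cap\{y\in S\}$. The preimage of $(0,\tau)$ is $L\cap V_\tau$.

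By Lemma \ref{lem:escape}, the intersections $L\cap V_\tau$ stay in a bounded set when $\tau\le0$ stays bounded. As $L$ and $V$ are proper, the preimage of $\{0\}\times[\tau,0]$ is therefore compact for each $\tau\le0$. In particular, $L$ does not coincide with $V_\tau$ on an open set. By positivity of intersections, $L\cap V_\tau$ is finite.

The functions $(\Phi,b,y)$ are global coordinates on the connected set $\{y\in S\}\subset\C^2$. So the local degree of $\Phi|_L$ at a point of $L\cap V_\tau$ is the local intersection number, up to one fixed sign. By homotopy invariance of the degree, the sum $d$ of the local intersection numbers does not depend on $\tau\le0$.

To compute $d$, let $\tau=-r^2$ with $r\to\infty$. By Lemma \ref{lem:escape}, there are no intersections for large $r$ unless $\theta_i\in S$ for some $i$. In that case all points of $L\cap V_\tau$ satisfy
\[
(z/r,\ x/r^2,\ y)\longrightarrow(0,-1,\theta_i).
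\]
So they lie on the $i$th sheet given by Lemma \ref{lem:split}. By that lemma and \eqref{eq:corr}, this sheet is a graph over the square $|u_1|,|u_2|\le\frac12$, where
\[
u_1=\Re(e^{-i\theta_i}z)/r,\qquad u_2=x/r^2+1 .
\]
On this square $y\to\theta_i$, $b/r\to0$ and $a/r-u_1\to0$ uniformly. Hence, by \eqref{eq:Phi},
\[
\big(\Phi_1/r,\ (\Phi_2-\tau)/r^2\big)\longrightarrow(u_1,u_2)
\]
uniformly. So the degree is $\pm1$, and $d=1$.

A tangency would contribute at least $2$ to $d$, and all other contributions are positive. So there is none.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We keep the assumptions of Section \ref{sec:asymp}. As $y$ is not constant, there is a point of $L$ where $H\neq0$. At any such point, $\theta_1<y<\theta_2$. We first find the function $\kappa$ of Lemma \ref{lem:holo}(c), and then integrate \eqref{eq:system}.

\begin{lemma}\label{lem:kappa}
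If $\ell_1\ne\ell_2$, then $\kappa=k_0(y)$ wherever $H\ne0$. If $\ell_1=\ell_2$, then $\theta_2=\theta_1+\pi$ and $\kappa=\cot(\theta_1-y)$ wherever $H\ne0$.
\end{lemma}

\begin{proof}
Suppose $\ell_1\neq\ell_2$, and fix a point where $H\ne0$. Since $k_0$ maps onto $\R$, there is $c$ with $y-c\in(\theta_1,\theta_2)$ and $k_0(y-c)=\kappa$. Note that $|c|<\theta_2-\theta_1$. By Lemma \ref{lem:tangent}, a JLT translator with range $(\theta_1+c,\theta_2+c)$ is tangent to $L$ at this point. By Proposition \ref{prop:count} it is not admissible, so $c=0$.

Now suppose $\ell_1=\ell_2$. If $\theta_2>\theta_1+\pi$, choose a range $S$ with $\theta_1+\pi\in S$, so that $\theta_1,\theta_2\notin S$. Since $L$ is connected, it has a point with $y=\theta_1+\pi$. Some translate of the JLT translator with range $S$ passes through this point, contrary to Proposition \ref{prop:count}. So $\theta_2=\theta_1+\pi$.

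Fix a point where $H\neq0$, and put $\psi_0=y+\arccot\kappa\in(y,y+\pi)$. Let $\varepsilon>0$ be small. As above, after a screw motion and a translation, a JLT translator with $|S|=\pi-\varepsilon$ is tangent to $L$ at this point. It has $\psi(y)=\psi_0$, so \eqref{eq:sector} gives
\[
S\supset[\psi_0-\pi+\varepsilon,\ \psi_0-\varepsilon].
\]
If $\psi_0\neq\theta_2$, then $(\psi_0-\pi,\psi_0)$ contains $\theta_1$ or $\theta_2$. The tangent JLT translator is then admissible for small $\varepsilon$, contrary to Proposition \ref{prop:count}. Hence $\psi_0=\theta_2$, which is the claim.
\end{proof}

In both cases $\kappa$ depends only on $y$. Work in a coordinate rectangle in $(b,y)$ about a point $X_0$ where $H\neq0$, and let primes denote derivatives in $y$. The first two equations of \eqref{eq:system} give
\[
a=\kappa b+f(y),\qquad \eta=(\kappa'-1-\kappa^2)\,b+g(y),\qquad\text{where }g=f'-\kappa f .
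\]
The last two give $\eta_y=(a\eta)_b$. Comparing the terms independent of $b$, we obtain the linear system
\begin{equation}\label{eq:fg}
f'=\kappa f+g,\qquad g'=\kappa g+(\kappa'-1-\kappa^2)f .
\end{equation}

Suppose $\ell_1\ne\ell_2$, so that $\kappa=k_0$. By Lemma \ref{lem:tangent}, we may first translate $L$ in $z$ and $x$ so that it is tangent to $V_0$ at $X_0$. By \eqref{eq:km}, $f$ and $g$ then vanish at $X_0$. By \eqref{eq:fg}, they vanish identically. So $a$, $\kappa$ and $\eta$ agree with the corresponding functions on $V_0$. By \eqref{eq:system}, so does $x$. Thus $L$ agrees with $V_0$ near $X_0$, and $L=V_0$ by analyticity.

Suppose $\ell_1=\ell_2$, so that $\kappa=\cot(\theta_1-y)$. Then $\kappa'=1+\kappa^2$, and \eqref{eq:fg} gives $\eta=g=\gamma/\sin(\theta_1-y)$ for a constant $\gamma\in\R$. The tangent vector to the level curves of $y$ is
\[
\partial_b=\big(e^{iy}(\kappa+i),\ \eta\big)=\frac{1}{\sin(\theta_1-y)}\,(e^{i\theta_1},\gamma).
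\]
So the constant vector $u=(e^{i\theta_1},\gamma)$ is tangent to $L$ near $X_0$, and hence everywhere by analyticity. As $L$ is Lagrangian, $Ju$ is normal to it. Thus $L$ is the product of $\R u$ with a curve in an affine complex line orthogonal to $u$. This curve translates under curve shortening flow and is not straight, so it is a grim reaper. This proves Theorem \ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:ancient}]
By the theorem of \cite{LSS1} quoted in the introduction, the flow is special Lagrangian or a translator. A special Lagrangian with entropy less than $3$ is a complex curve of quadratic area growth for a hyperk\"ahler rotated complex structure. It is therefore algebraic, of degree at most $2$. Being connected and nonflat, it is a smooth conic, that is, a Lawlor neck or a parabola. For translators we apply Theorem \ref{thm:main}. The angle of a grim reaper cylinder has oscillation $\pi$, so it is not almost calibrated.
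\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:blowup}]
A smooth blow-up limit is an almost calibrated ancient flow in $\C^2$. By monotonicity, its entropy is at most the Gaussian density at the limit of the base points, so it is less than $3$.

The limit is also exact. Indeed, by rationality, the periods of the Liouville form over loops of $L_t$ in a Darboux ball lie in a fixed discrete subgroup of $\R$. Loops which converge after rescaling have periods tending to zero before rescaling, so these periods vanish. The first assertion now follows from Corollary \ref{cor:ancient}.

If \eqref{eq:ratio} fails, there are $c>0$, times $t_j\nearrow T$ and points of $L_{t_j}$ where $|H|\ge c\Lambda_j$. Here $\Lambda_j=\max_{t'\le t_j}\max_{L_{t'}}|A|\to\infty$. Rescaling by $\Lambda_j$ about these points gives flows with $|A|\le1$ for $t\le0$. A subsequence converges smoothly to an ancient flow with $H\neq0$ at the base point. The component through that point is not minimal, so it is a JLT translator.
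\end{proof}

\end{document}
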